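\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cE{\mathcal{E}}
\newcommand\cC{\mathcal{C}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\supp}{supp}

\title[Heat kernel decay on percolation clusters]{Weighted Nash inequalities and heat kernel decay on percolation clusters of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On transitive graphs of exponential growth, we determine up to multiplicative constants the logarithm of the return probability of the random walk on infinite percolation clusters, in the whole supercritical phase. The answer depends only on the isoperimetric function of the graph. In the amenable case the decay is always slower than $\exp(-n^{1/3})$, and on the lamplighter group and polycyclic groups of exponential growth it is $\exp(-(n/\log n)^{1/3})$. This settles, for graphs of exponential growth, Pete's question of whether heat kernel decay survives percolation. We use a Nash inequality with a random weight, of the kind introduced by Boutayeb, Coulhon and Sikora, and carry the weight across the semigroup by mass transport. The main probabilistic step is an exponential bound for the intrinsic radius of finite clusters.
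\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $G$ be an infinite connected vertex-transitive graph of finite degree $D$, and let $o$ be one of its vertices. Write $B(x,r)$ for the closed ball of the graph distance, $V(r)=|B(o,r)|$, and $\partial S$ for the set of edges with exactly one end in $S$. The isoperimetric function of $G$ is
$$\Phi(m):=\min\{|\partial S|:\ m\le |S|<\infty\},\qquad m\ge1,$$
and $G$ is called amenable if $\inf_m\Phi(m)/m=0$. Let $P^G_n(x,y)$ be the transition probabilities of the simple random walk on $G$.

On $\Z^d$, $P^G_{2n}(o,o)$ is of order $n^{-d/2}$. Faster growth forces faster decay. If $V(r)\ge c\exp(cr^\alpha)$ with $0<\alpha\le1$, the inequality of Coulhon and Saloff-Coste \cite{CSC,SC} gives
\begin{equation}\tag{$I_\alpha$}\label{Ia}
\Phi(m)\ge c\,m(\log 2m)^{-1/\alpha},
\end{equation}
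and one has Varopoulos' estimate \cite{Va,SC}
\begin{equation}\tag{$V_\alpha$}\label{Va}
P^G_{2n}(o,o)\le C\exp\left(-cn^{\alpha/(\alpha+2)}\right).
\end{equation}
For exponential growth the exponent is $1/3$. It is attained on the lamplighter group $\Z_2\wr\Z$ and on polycyclic groups of exponential growth, see \cite{CGP}.

\bigskip

Now keep each edge independently with probability $p$. Above a critical value $p_c$, the resulting graph has infinite clusters. Benjamini, Lyons and Schramm \cite{BLS} began the comparison of the walk on these clusters with the walk on $G$, and Pete \cite[Section 1]{Pe} asked whether transience, speed and heat kernel decay survive percolation on a transitive graph for all $p>p_c$. Transience does, by the recent work of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}; see also \cite{Hu}.

The heat kernel is understood in two opposite situations. On $\Z^d$ the decay $n^{-d/2}$ survives (Mathieu and Remy \cite{MR}, Barlow \cite{Ba}, see also \cite{Pe}). On non-amenable graphs, Hermon and Hutchcroft \cite{HH}, using a theorem of Vir\'ag \cite{Vi}, showed that exponential decay is replaced by $\exp(-n^{1/3})$; see \cite{HMT} for related bounds on random trees. In between lie the amenable graphs of superpolynomial growth. Anchored isoperimetric inequalities are now available for their clusters \cite{Hu,DERST,DLRSV}, but to our knowledge the decay rate was not known for any of them.

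Uniform functional inequalities are of no use here, since an infinite cluster contains arbitrarily long one-dimensional pieces. On $\Z^d$ the defects within distance $n$ of the origin have polylogarithmic size, and can be neglected. Under exponential growth they are much larger, and we shall see that they govern the decay.

\bigskip

We use a type of inequality introduced by Boutayeb, Coulhon and Sikora \cite{BCS}. They characterise heat kernel bounds that vary from point to point by the Nash inequalities
\begin{equation}\tag{$N^v$}\label{N}
\|f\|_2^2\le C_N\left(\|fv^{-1/2}\|_1^2+r^2\cE(f)\right),
\end{equation}
in which the weight $v$ depends on the point and on the scale $r$, and need not be related to the volume of balls. To deduce a heat kernel bound, one has to move the weight from one side of the semigroup to the other. They do so by finite propagation speed, assuming that the space is doubling and that $v$ varies slowly. Both assumptions fail on our clusters. But on an amenable graph a stationary weight can be moved in the mean by mass transport, however irregular it is. The problem becomes that of finding a good random weight. Weighted Nash inequalities of a different form were used for random media on $\Z^d$ by Mourrat and Otto \cite{MO}.

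\subsection{Framework and main results}

Throughout, $p_c<p<1$ and $G$ has superpolynomial growth, that is, $V(r)/r^N\to\infty$ for every $N$. By \cite{CSC,SC}, this implies
\begin{equation}\tag{$I$}\label{I}
\Phi(m)\ge c_\eps m^{1-\eps},\qquad\forall\,\eps\in(0,1),\ m\ge1.
\end{equation}
Let $\omega$ be the random set of open edges, $\PP_p$ or $\PP$ its law, $\cC_x$ the cluster of $x$, and $M$ the union of the infinite clusters. A set is $\omega$-connected if any two of its points are joined by an open path inside it. Put $\partial_\omega S=\partial S\cap\omega$, and let $B_\omega(x,r)$ be the closed ball for the intrinsic distance, which is measured along open paths.

Let $P_n(x,y)$ be the transition probabilities of the simple random walk on $M$, $P$ its Markov operator, and $L=I-P$. Norms are taken with respect to the measure $\mu(x)=\deg_\omega x$ on $M$, so that $1\le\mu\le D$ and
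$$\cE(f):=\langle Lf,f\rangle=\sum_{\{x,y\}\in\omega}|f(x)-f(y)|^2\le2\|f\|_2^2.$$

We shall use two results on supercritical percolation. For all $p\in(p_c,1)$ there exist $c,C>0$ such that, for every finite non-empty set $S$ and every $m\ge1$,
\begin{equation}\tag{$S_1$}\label{S1}
\PP_p(S\cap M=\emptyset)\le e^{-c\Phi(|S|)},
\end{equation}
\begin{equation}\tag{$S_2$}\label{S2}
e^{-C\Phi(m)}\le\PP_p(m\le|\cC_o|<\infty)\le e^{-c\Phi(m)}.
\end{equation}
The upper bounds are contained in \cite[Theorems 2 and 1]{DERST}. The lower bound is due to Easo, Severo and Tassion \cite[Comment 9]{EST}; see \cite[Section 1.1]{DERST}.

\bigskip

The decay rate is given by the function
$$\Theta(t):=\inf_{m\ge1}\left(\Phi(m)+\sqrt{t/m}\right),\qquad t\ge1.$$

\begin{theorem}\label{main}
Let $G$ be a transitive graph of exponential growth, or more generally one that satisfies $(I_1)$, and let $p_c<p<1$. Then almost surely, for every $x\in M$,
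$$0<\liminf_{n\to\infty}\frac{-\log P_{2n}(x,x)}{\Theta(n)}\le\limsup_{n\to\infty}\frac{-\log P_{2n}(x,x)}{\Theta(n)}<\infty.$$
\end{theorem}

The formula can be read as follows. A piece of cluster with $m$ vertices, attached to the rest by a bare path of length $\ell$, costs $\Phi(m)+\ell$ on the logarithmic scale. Keeping the walk there for time $t$ costs $t/(m\ell)$. Minimising the sum in $\ell$ and $m$ gives $\Theta(t)$, up to a constant. The theorem says that such traps can be reached and that there are no better ones.

If $G$ is non-amenable, then $\Theta(n)\simeq n^{1/3}$ and the theorem is \cite[Corollary 1.5]{HH}. We therefore only have to treat amenable graphs, for which we prove more. Set
$$h(m):=\max_{j\in\mathbb N,\ 1\le j\le m}\frac{j}{\Phi(j)},\qquad\Gamma(t):=\sup\{s\ge0:\ s\,h(e^s)^2\le t\}.$$

\begin{theorem}\label{general}
Let $G$ be an amenable transitive graph of superpolynomial growth and let $p_c<p<1$. There exist $c,C>0$ such that almost surely, for every $x\in M$ and all large $n$,
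$$e^{-C\Theta(n)}\le P_{2n}(x,x)\le e^{-c\min(\Theta(n),\Gamma(n))}.$$
The same bounds hold for $\EE[P_{2n}(o,o)\mid o\in M]$.
\end{theorem}

Let us record some elementary facts. The functions $\Theta$ and $\Gamma$ are non-decreasing, and
\begin{equation}\label{doub}
\Theta(2t)\le2\Theta(t),\qquad\Gamma(2t)\le2\Gamma(t).
\end{equation}
Comparing $m$ with $t^{1/3}$, and using $h(m)\le m$, one finds
\begin{equation}\label{size}
c_\eps t^{1/3-\eps}\le\Theta(t)\le Ct^{1/3},\qquad\Gamma(t)\ge c\log t.
\end{equation}
Under \eqref{Ia}, $\Gamma(t)\ge ct^{\alpha/(\alpha+2)}$. In particular $\Gamma\ge c\Theta$ under $(I_1)$, so that Theorem \ref{general} implies Theorem \ref{main}.

Taking disjoint copies of a finite set $F$ gives $\Phi(m)\le\lceil m/|F|\rceil|\partial F|$. Hence $\Phi(m)=o(m)$ if $G$ is amenable, and the choice $m=At^{1/3}$ with $A$ large shows that $\Theta(t)=o(t^{1/3})$. The lamplighter group and polycyclic groups have sets $F_j$ with $|F_j|\le e^{Cj}$ and $|\partial F_j|\le C|F_j|/j$ (see \cite{Pi,CGP}). When their growth is exponential, it follows that $\Phi(m)\simeq m/\log2m$. We obtain:

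\begin{coro}\label{cor}
Let $p_c<p<1$. Almost surely, the following hold for every $x\in M$.
\begin{enumerate}
\item If $V(r)\ge c\exp(cr^\alpha)$ with $\alpha<1$, then $P_{2n}(x,x)$ satisfies the bound \eqref{Va}.
\item If $G$ has exponential growth, then $P_{2n}(x,x)$ satisfies the bound $(V_1)$ if and only if $G$ is non-amenable.
\item If $G$ is a Cayley graph of $\Z_2\wr\Z$ or of a polycyclic group of exponential growth, then $-\log P_{2n}(x,x)\simeq(n/\log n)^{1/3}$ as $n\to\infty$.
\end{enumerate}
\end{coro}

Thus the heat kernel decay of a graph of exponential growth never survives percolation with $p<1$.

For the upper bound we must show that a long narrow passage is exponentially costly in its length, even when it is folded inside a F\o lner set. This has a consequence of independent interest. The analogous estimate for the distance of $G$ is in \cite[Theorem 1]{DERST}.

\begin{theorem}\label{radius}
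Let $G$ be a transitive graph of superpolynomial growth and let $p_c<p<1$. Then
$$\PP\big(|\cC_o|<\infty,\ \cC_o\not\subset B_\omega(o,\ell)\big)\le Ce^{-c\ell},\qquad\forall\,\ell\ge1.$$
\end{theorem}

\bigskip

The paper is organised as follows.

\medskip

Section \ref{FA} is analytic. We recall the easy implication of \cite{BCS}, construct a weight for which \eqref{N} holds, and derive an averaged heat kernel bound from \eqref{N}.

\medskip

Section \ref{GEO} contains the percolation estimates that control this weight, and the proof of Theorem \ref{radius}.

\medskip

In Section \ref{HK} we prove the two halves of Theorem \ref{general}.

\bigskip

{\bf Notation.} Constants $c,C>0$ depend only on $G$ and $p$, and need not be the same from one line to the next. We write $f\simeq g$ for $cg\le f\le Cg$, and $\kappa=\min(p,1-p)$. An edge touches $S$ if it has at least one end in $S$. Enumerations of the vertices and of the edges are fixed once and for all.

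\section{Weighted Nash inequalities}\label{FA}

It is convenient to work in continuous time. Let $q_t(x,y)$ be the transition probabilities of
\begin{equation}\label{poisson}
e^{-tL}=\sum_{j\ge0}e^{-t}\frac{t^j}{j!}P^j.
\end{equation}
By the spectral theorem, $q_t(x,x)$ is non-increasing in $t$, and $P_j(x,x)\le P_{2n}(x,x)$ for $j\ge2n$. A Poisson variable of mean $n/2$ is even and at most $2n$ with probability at least $1/4$. One of mean $4n$ is less than $2n$ with probability at most $e^{-cn}$. Therefore
\begin{equation}\label{disc}
q_{4n}(x,x)-e^{-cn}\le P_{2n}(x,x)\le4q_{n/2}(x,x).
\end{equation}

\subsection{From the heat kernel to Nash}

Here and in Section \ref{IN}, $\omega$ is fixed. The first inequality below is the logarithmic Nash inequality of \cite[Section 2.2]{BCS} with the best possible weight; the argument goes back to \cite{Co}. We shall use it for lower bounds.

\begin{proposition}\label{easy}
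Let $t>0$ and $v(x)=\mu(x)/q_t(x,x)$. For every finitely supported $f\ne0$ on $M$,
$$\exp\left(-t\frac{\cE(f)}{\|f\|_2^2}\right)\le\frac{\|fv^{-1/2}\|_1^2}{\|f\|_2^2}\le\sum_{x\in\supp f}q_t(x,x).$$
\end{proposition}

\begin{proof}
Jensen's inequality for the spectral measure of $f$ bounds the left side by $\|e^{-tL/2}f\|_2^2/\|f\|_2^2$. Since $\|e^{-tL/2}\one_{\{x\}}\|_2=\mu(x)v(x)^{-1/2}$, we have $\|e^{-tL/2}f\|_2\le\|fv^{-1/2}\|_1$. The second inequality is Cauchy--Schwarz.
\end{proof}

\subsection{From isoperimetry and intrinsic growth to Nash}\label{IN}

Let $m,\ell,W\ge1$ and $H>0$. Say that $x\in M$ is regular if
\begin{itemize}
\item[$(R_1)$] $|B_\omega(x,\ell)|>m$;
\item[$(R_2)$] $|S|\le H|\partial_\omega S|$ for every $\omega$-connected $S\ni x$ with $m<|S|\le W$.
\end{itemize}
Let $T$ be the set of vertices of $M$ that are not regular.

\begin{proposition}\label{nash}
Let $r^2=m\ell+H^2$, and let $v=W$ on $M\setminus T$ and $v=r^{-2}$ on $T$. Then \eqref{N} holds for all $f\in\ell^1(M,\mu)$, with $C_N$ depending only on $D$.
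\end{proposition}

\begin{proof}
We first prove a Faber--Krahn inequality: if $g\ge0$ is supported on at most $W$ vertices, all regular, then
\begin{equation}\label{fk}
\|g\|_2^2\le Cr^2\cE(g).
\end{equation}
For $s\ge0$, call an $\omega$-connected component of $\{g>s\}$ large if it has more than $m$ vertices, and small otherwise. Let $A_s$ and $A'_s$ be the unions of the large and of the small components. Then $g=g_1+g_2$, where
$$g_1=\int_0^\infty\one_{A_s}\,ds,\qquad g_2=\int_0^\infty\one_{A'_s}\,ds.$$
An open edge leaving $A_s$ or $A'_s$ leaves $\{g>s\}$. Hence $\cE(g_1),\cE(g_2)\le\cE(g)$.

The sets $A_s$ decrease with $s$, so they are the superlevel sets of $g_1$. By $(R_2)$, $\mu(A_s)\le DH|\partial_\omega A_s|$. Cheeger's argument gives
$$\|g_1\|_2^2\le DH\sum_{\{x,y\}\in\omega}|g_1(x)^2-g_1(y)^2|\le\sqrt2DH\,\cE(g_1)^{1/2}\|g_1\|_2,$$
that is, $\|g_1\|_2^2\le2D^2H^2\cE(g_1)$.

Two small components, possibly at different levels, are nested as soon as they meet or are joined by an open edge. So the support of $g_2$ is a disjoint union of sets $S$ with $|S|\le m$, and no open edge touches two of them. By $(R_1)$, each $x\in S$ is joined to a zero of $g_2$ by a path of at most $\ell$ open edges touching $S$. Thus $g_2(x)^2$ is at most $\ell$ times the energy of $g_2$ on the edges touching $S$. Summing, $\|g_2\|_2^2\le Dm\ell\,\cE(g_2)$, and \eqref{fk} follows.

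We pass to \eqref{N} by Grigor'yan's truncation \cite{Gr}, as in \cite[Section 3.3]{BCS}. We may assume $f\ge0$. Put $f'=f\one_{M\setminus T}$ and $\tau=\|f'\|_1/W$. Then \eqref{fk} applies to $g=(f'-\tau)_+$, and
$$\|f'\|_2^2\le2\|g\|_2^2+2\tau\|f'\|_1\le Cr^2\cE(f')+2\|f'\|_1^2/W.$$
Moreover $\cE(f')\le2\cE(f)+4\|f\one_T\|_2^2$ and $\|f\one_T\|_2\le\|f\one_T\|_1$. Since $r\ge1$, we get
$$\|f\|_2^2\le C\left(r^2\cE(f)+\|f'\|_1^2/W+r^2\|f\one_T\|_1^2\right),$$
which implies \eqref{N}.
\end{proof}

\subsection{A converse in the amenable case}

A function $w(x,\omega)$ is called covariant if $w(\gamma x,\gamma\omega)=w(x,\omega)$ for every automorphism $\gamma$ of $G$. Its law then does not depend on $x$. The next lemma plays a role similar to that of the commutation results of \cite[Section 4.1]{BCS}. It is an instance of the mass transport principle (see \cite[Chapter 8]{LP}).

\begin{lemma}\label{comm}
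Assume that $G$ is amenable. If $w\ge0$ is bounded and covariant, then for all $t>0$,
$$\EE\left[\mu(o)\,e^{-tL}w(o);\,o\in M\right]\le\EE\left[\mu(o)w(o);\,o\in M\right].$$
\end{lemma}

\begin{proof}
Let $F$ be a finite set and $F_j$ its $j$-neighbourhood in $G$. The operator $P^j$ has propagation at most $j$, that is, $\one_FP^j=\one_FP^j\one_{F_j}$. It is also a contraction of $\ell^1(M,\mu)$. Hence $\|\one_FP^jw\|_1\le\|\one_{F_j}w\|_1$, and taking expectations,
$$|F|\,\EE\left[\mu(o)P^jw(o);\,o\in M\right]\le|F_j|\,\EE\left[\mu(o)w(o);\,o\in M\right].$$
As $|F_j|\le|F|+D^j|\partial F|$, the ratio $|F_j|/|F|$ can be made arbitrarily close to $1$. It remains to sum over $j$ by means of \eqref{poisson}.
\end{proof}

\begin{proposition}\label{converse}
Assume that $G$ is amenable. Let $r>0$, and let $v>0$ be covariant with $1/v$ bounded. If \eqref{N} holds almost surely, then for all $t>0$,
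$$\EE\left[q_t(o,o);\,o\in M\right]\le\exp\left(-\frac{t}{C_Nr^2}\right)+C_ND\,\EE\left[\frac1{v(o)};\,o\in M\right].$$
\end{proposition}

\begin{proof}
For $o\in M$, put $u_t(x)=q_t(o,x)/\mu(x)$. Then $\mu(o)\|u_t\|_2^2=q_{2t}(o,o)$ and $\frac d{dt}\|u_t\|_2^2=-2\cE(u_t)$. By Jensen's inequality,
$$\|u_tv^{-1/2}\|_1^2\le e^{-tL}(1/v)(o).$$
Apply \eqref{N} to $u_t$, multiply by $\mu(o)$, and take expectations. With $\varphi(t)=\EE[q_{2t}(o,o);o\in M]$ and $a=C_ND\,\EE[1/v(o);o\in M]$, Lemma \ref{comm} gives
$$\varphi(t)\le a-\tfrac12C_Nr^2\varphi'(t).$$
Since $\varphi(0)\le1$, it follows that $\varphi(t)\le a+\exp(-2t/(C_Nr^2))$.
\end{proof}

\section{Geometry of the clusters}\label{GEO}

We now estimate the probabilities that $(R_1)$ and $(R_2)$ fail. Amenability is not needed in this section.

\subsection{Pockets and explorations}

We start with an argument of Pete \cite[Appendix]{CPP}, \cite{Pe}. Let $b$ be an integer and let $K\ni x$ have $j$ vertices. The probability that $K$ is $\omega$-connected with $|\partial_\omega K|\le b$ equals
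$$\PP(\cC_x=K)\sum_{i\le b}\binom{|\partial K|}i\left(\frac p{1-p}\right)^i\le(Cj)^b\,\PP(\cC_x=K).$$
By \eqref{S2},
\begin{equation}\label{count}
\EE\,\#\{K\ni x\ \omega\text{-connected}:|K|=j,\ |\partial_\omega K|\le b\}\le(Cj)^be^{-c\Phi(j)}.
\end{equation}
Call $K$ an $m$-pocket if it is $\omega$-connected, $m\le|K|<2m$, and $|\partial_\omega K|\le m^{2/3}$. This event depends only on the edges touching $K$. By \eqref{count} and \eqref{I}, for large $m$,
\begin{equation}\label{pocket}
\sum_{K\ni x}\PP(K\text{ is an $m$-pocket})\le\exp(-m^{0.98}).
\end{equation}

We would like to multiply these bounds along a chain of pockets. Disjoint pockets may share most of their closed boundary edges, so inequalities for disjoint occurrence do not apply. We shall instead examine each pocket at the moment when it is first met.

An exploration of length $N$ is a sequence of random vertices $x_1,\dots,x_N$, with repetitions allowed, in which each $x_s$ is chosen by a deterministic rule from $x_1,\dots,x_{s-1}$ and the states of the edges with \emph{both} ends among these vertices.

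\begin{lemma}\label{contact}
There exists $m_0$ such that, for all $m\ge m_0$, all integers $J\ge1$, and every exploration of length $N\le m^3J$,
$$\PP\big(\{x_1,\dots,x_N\}\text{ meets $J$ disjoint $m$-pockets}\big)\le\exp(-Jm^{0.9}).$$
\end{lemma}

\begin{proof}
Put $Q=\lceil m^{0.05}\rceil$, $b=2Dm/Q$, and $J'=\lceil J/Q\rceil$. Given $J$ disjoint $m$-pockets, colour them with $Q$ colours so as to minimise the number of edges of $G$ joining distinct pockets of the same colour. Each pocket then sends at most $b$ edges to the others of its colour, since otherwise recolouring it would lower this number. Keep $J'$ pockets of one colour, and order them by the times $s_1<\dots<s_{J'}$ at which the exploration first meets them.

Fix these times. Let $Z_i$ be the number of sequences $(K_1,\dots,K_i)$ of disjoint $m$-pockets such that each $K_a$ is first met at time $s_a$ and sends at most $b$ edges to $K_1\cup\dots\cup K_{a-1}$. Put $Z_0=1$. We claim that
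\begin{equation}\label{step}
\EE Z_i\le\kappa^{-b}\exp(-m^{0.98})\,\EE Z_{i-1}.
\end{equation}
Fix sets $K_1,\dots,K_{i-1}$. Condition on $x_1,\dots,x_{s_i-1}$, on the states of the edges between these vertices, and on the states of the edges touching $K_1\cup\dots\cup K_{i-1}$. By the definition of an exploration, this only fixes the states of the edges just named. It determines $x_{s_i}$, and also whether $(K_1,\dots,K_{i-1})$ is counted by $Z_{i-1}$.

A candidate $K$ for $K_i$ contains $x_{s_i}$, avoids $x_1,\dots,x_{s_i-1}$ and the previous pockets, and sends at most $b$ edges to those pockets. So at most $b$ of the edges touching $K$ have been fixed. The conditional probability that $K$ is an $m$-pocket is therefore at most $\kappa^{-b}$ times the unconditional one. Now \eqref{step} follows from \eqref{pocket}.

Since $b\le2Dm^{0.95}$, we get $\EE Z_{J'}\le\exp(-J'm^{0.97})$ for large $m$. There are $\binom N{J'}\le(em^3Q)^{J'}$ choices of times. The probability in the statement is thus at most $\exp(-J'm^{0.96})\le\exp(-Jm^{0.9})$.
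\end{proof}

\subsection{Growth of intrinsic balls}

\begin{proposition}\label{thin}
For an integer $\ell\ge1$, let $\mathcal A_\ell$ be the event that some vertex lies at intrinsic distance $\ell$ from $o$ and that $|B_\omega(o,3\ell)|\le\ell^{3/2}$. Then $\PP(\mathcal A_\ell)\le Ce^{-c\ell}$.
\end{proposition}

\begin{proof}
Let $r_0$ be a large power of $2$, depending only on $G$ and $p$. We may assume that $\ell$ is large in terms of $r_0$. On $\mathcal A_\ell$, choose an intrinsic geodesic $o=\gamma_0,\dots,\gamma_\ell$. For $0\le j<\ell$, let $\rho_j$ be the least power of two $r\ge r_0$ such that
$$|B_\omega(\gamma_j,r)|\le r^{3/2}.$$
It exists, because the power of two in $[\ell,2\ell)$ has this property.

Let $r=\rho_j$. The balls $B_\omega(\gamma_j,i)$, $r/2\le i<r$, have disjoint open boundaries. So one of them, say $K_j$, satisfies $|\partial_\omega K_j|\le2Dr^{1/2}$. We have $r/2\le|K_j|\le r^{3/2}$, and even $|K_j|>(r/2)^{3/2}$ if $r>r_0$. Thus $K_j$ is an $m$-pocket for a power of two $m$ such that
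$$r_0/2\le m\le r_0^{3/2}\ \text{ if }r=r_0,\qquad r^{3/2}/6\le m\le r^{3/2}\ \text{ if }r>r_0.$$
If $\rho_j=\rho_{j'}=r$ and $|j-j'|\ge2r$, then $K_j$ and $K_{j'}$ are disjoint, since $\gamma$ is a geodesic.

\medskip

\emph{First case: for some $r>r_0$, at least $\ell r^{-1/4}$ indices satisfy $\rho_j=r$.} There are at most three values of $m$ for this $r$. For one of them, $\gamma_0,\dots,\gamma_{\ell-1}$ meets $J=\lceil\ell r^{-5/4}/6\rceil$ disjoint $m$-pockets. A deterministic path is an exploration, there are at most $D^\ell$ paths, and $\ell\le m^3J$. By Lemma \ref{contact}, this case has probability at most
$$\sum_{r>r_0}3D^\ell\exp\left(-\ell r^{0.1}/36\right)\le e^{-\ell},$$
where the sum runs over powers of two.

\medskip

\emph{Second case: there is no such $r$.} Then at most $6\ell r_0^{-1/4}$ indices satisfy $\rho_j>r_0$. The factor $D^\ell$ is now too large, and we describe $\gamma$ more economically. Starting from $j=0$, move from $j$ to $j+r_0$ if $\rho_j=r_0$ and $j+r_0\le\ell$ (a long move), and to $j+1$ otherwise (a short move), until $j=\ell$. There are at most $7\ell r_0^{-1/4}$ short moves, hence between $\ell/(2r_0)$ and $\ell/r_0$ long ones.

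Encode a short move by the rank of $\gamma_{j+1}$ among the neighbours of $\gamma_j$. Encode a long move, with a different set of letters, by the rank of $\gamma_{j+r_0}$ in $B_\omega(\gamma_j,r_0)$. This gives a word of length at most $8\ell r_0^{-1/4}$ in an alphabet of at most $D+r_0^{3/2}$ letters. For large $r_0$, there are at most $\exp(\ell r_0^{-1/5})$ such words.

Every such word defines an exploration starting at $o$. For a short letter, list the designated neighbour of the current vertex $y$ and move there. For a long letter, determine $B_\omega(y,r_0)$ by breadth-first search, listing all neighbours in $G$ of each vertex found, and move to the designated point of this ball. If more than $r_0^{3/2}$ vertices are found, or if the letter designates no point, stop. After padding with repetitions, the exploration has length $N=\lfloor\ell r_0^{3/2}\rfloor$.

The exploration defined by the word of $\gamma$ meets $K_j$ whenever a long move starts at $j$. Keep every second long move, and then the most frequent value of $m$, out of at most $\log_2r_0$ values. We find that it meets
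$$J=\left\lceil\frac{\ell}{4r_0\log_2r_0}\right\rceil$$
disjoint $m$-pockets, with $m\ge r_0/2$ and hence $N\le m^3J$. By Lemma \ref{contact}, the second case has probability at most
$$(\log_2r_0)\exp\left(\ell r_0^{-1/5}-\frac{\ell r_0^{-1/10}}{8\log_2r_0}\right).$$
This is at most $Ce^{-c\ell}$ if $r_0$ is large enough.
\end{proof}

Theorem \ref{radius} follows. Indeed, for integer $\ell$, the event in that theorem is contained in $\mathcal A_\ell\cup\{\ell^{3/2}\le|\cC_o|<\infty\}$, and one applies \eqref{S2} together with $\Phi(\ell^{3/2})\ge c\ell$.

\subsection{Isoperimetry of large sets}

Anchored isoperimetric inequalities with a failure probability exponentially small in $\Phi$ are due to Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven \cite{DLRSV}, and we claim no novelty for the next statement. For completeness we derive the form we need from \eqref{S1}. Step 1 is the count of important separators from \cite{Ma,CLL}, and Step 2 uses the sprinkling argument of \cite{ACCFR}.

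\begin{proposition}\label{iso}
There exists $c_0>0$ such that, for all $j\ge1$, the probability that some finite $\omega$-connected $S\ni o$ satisfies $|S|\ge j$ and $|\partial_\omega S|\le c_0\Phi(j)$ is at most $Ce^{-c\Phi(j)}$.
\end{proposition}

\begin{proof}
We may assume that $j$ is large. Fix $p_c<p_0<p_1<p$. Give the edges independent capacities $\xi(e)$, equal to $0,1,2$ with probabilities $1-p$, $p-p_1$, $p_1$, and let $\omega=\{\xi\ge1\}$. Write $\xi(\partial S)$ for the total capacity of $\partial S$. Call a finite $\omega$-connected $S\ni o$ important if $\xi(\partial S')>\xi(\partial S)$ for every finite $\omega$-connected $S'\supsetneq S$. For an integer $a$, let $\mathcal I_S^a$ be the event that $S$ is important and $\xi(\partial S)\le a$.

By \eqref{count}, almost surely only finitely many finite $\omega$-connected $S\ni o$ satisfy $\xi(\partial S)\le a$. The maximal ones are important. Since $\xi(\partial S)\le2|\partial_\omega S|$, it suffices to find $a\ge c\Phi(j)$ such that
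\begin{equation}\label{goal}
\sum_{|S|\ge j}\PP(\mathcal I_S^a)\le2e^{-a}.
\end{equation}

\emph{Step 1: at most $4^a$ of the events $\mathcal I_S^a$ occur.} Let $\lambda(X)$ be the minimum of $\xi(\partial S')$ over finite $S'\supset X$. We reconstruct an important $S$ with $\xi(\partial S)\le a$, starting from $X=\{o\}$. Take the first open edge from $X$ to a vertex $y\notin X$ that has not been rejected.

If $\lambda(X\cup\{y\})=\lambda(X)$, there is an $\omega$-connected $S'\supset X\cup\{y\}$ with $\xi(\partial S')=\lambda(X)\le\xi(\partial(S\cap S'))$. By submodularity, $\xi(\partial(S\cup S'))\le\xi(\partial S)$. So $y\in S$, and we add $y$ to $X$. Otherwise we ask whether $y\in S$, and add $y$ or reject the edge accordingly. The process ends with $X=S$. There are at most $a$ positive answers, since each increases $\lambda(X)\le a$, and at most $a$ negative ones. This proves the claim.

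\medskip

\emph{Step 2: disjoint paths.} Fix $S$ with $|S|\ge j$, and let $u=\lfloor c_1\Phi(j)\rfloor$. Let $\mathcal P_S$ be the event that there are $u$ edge-disjoint infinite self-avoiding paths that start with an edge of $\partial S$ and then stay outside $S$, on edges of capacity $2$. If $\mathcal P_S$ fails, Menger's theorem shows that $S$ can be cut off from infinity in the graph $\{\xi=2\}$ by deleting fewer than $u$ edges. Thinning this graph to density $p_0$ gives
$$(1-p_0/p_1)^u\,\PP(\mathcal P_S^c)\le\PP_{p_0}(S\cap M=\emptyset).$$
By \eqref{S1}, $\PP(\mathcal P_S)\ge1/2$ if $c_1$ is small.

For finite $U$ disjoint from $S$, let $\inn(U)$ be the capacity between $S$ and $U$, and $\out(U)$ the capacity between $U$ and the complement of $S\cup U$. An $\omega$-connected $S\ni o$ is important if and only if
\begin{equation}\label{crit}
\out(U)>\inn(U)\quad\text{whenever }\inn(U)>0,
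\end{equation}
as one sees by considering the $\omega$-connected component of $S$ in $S\cup U$. Given the capacities of the edges touching $S$, the event $\mathcal I_S^a$ is therefore increasing in the remaining ones. The event $\mathcal P_S$ is increasing and depends only on the remaining ones. By Harris' inequality,
\begin{equation}\label{harris}
\PP(\mathcal I_S^a)\le2\PP(\mathcal I_S^a\cap\mathcal P_S).
\end{equation}

\emph{Step 3: opening boundary edges.} Assume that $\mathcal I_S^a\cap\mathcal P_S$ occurs.  Let $Y$ consist of those first edges of the $u$ paths that are closed, so that $|Y|\ge u-a$. Let $Y(U)$ be the number of edges of $Y$ that end in $U$. The paths give $\out(U)\ge2Y(U)$. Hence the integer-valued submodular function
$$g(U)=\out(U)-\inn(U)-2Y(U)$$
is at least $-a$. Its minimisers are stable under intersection, so there is a smallest one, $U_0$. If $g(U_0)<0$, then $Y(U_0)\ge1$ by \eqref{crit}, and removing from $Y$ an edge that ends in $U_0$ increases $\min g$. After at most $a$ removals we have $g\ge0$ and $|Y|\ge u-2a$.

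Now raise the capacity of any $a$ edges of $Y$ from $0$ to $1$. Condition \eqref{crit} persists: if one of these edges ends in $U$, use $g(U)\ge0$, and otherwise nothing has changed. So the new configuration belongs to $\mathcal I_S^{2a}$. Each configuration of $\mathcal I_S^{2a}$ is obtained in at most $\binom{2a}a\le4^a$ ways. With $\beta=(p-p_1)/(1-p)$, we get
$$\binom{u-2a}a\beta^a\,\PP(\mathcal I_S^a\cap\mathcal P_S)\le4^a\,\PP(\mathcal I_S^{2a}).$$
Take $a=\lfloor\eps u\rfloor$ with $\eps\le1/4$, so that the binomial coefficient is at least $(2\eps)^{-a}$. By \eqref{harris} and Step 1, the sum in \eqref{goal} is at most $2(128\eps/\beta)^a$. A small $\eps$ gives \eqref{goal}.
\end{proof}

\section{Heat kernel bounds}\label{HK}

\subsection{From Nash to the upper bound}

\begin{proposition}\label{upper}
Assume that $G$ is amenable. For large $t$,
$$\EE\left[q_t(o,o);\,o\in M\right]\le Ce^{-c\min(\Theta(t),\Gamma(t))}.$$
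\end{proposition}

\begin{proof}
Put $k=\Theta(t)/2$ and $s=\Gamma(t)/2$. We apply Proposition \ref{nash} with
$$m=t/k^2,\qquad\ell=3\lceil k\rceil,\qquad W=e^s,\qquad H=h(W)/c_0.$$
By \eqref{size}, $k\ge t^{0.3}$ and $1\le m\le k^{4/3}$ for large $t$. The definition of $\Theta$ gives $2k\le\Phi(m)+k$, that is, $\Phi(m)\ge k$. The definition of $\Gamma$ gives $h(W)^2\le t/s$. Hence
$$r^2=m\ell+H^2\le\frac{Ct}{\min(k,s)}.$$

If $o\in M$ and $(R_1)$ fails at $o$, then $\mathcal A_{\lceil k\rceil}$ occurs. If $(R_2)$ fails, some $\omega$-connected $S\ni o$ with $m<|S|\le W$ satisfies $|\partial_\omega S|<c_0\Phi(|S|)$. By Propositions \ref{thin} and \ref{iso}, and by \eqref{I},
$$\PP(o\in T)\le Ce^{-ck}+C\sum_{j>m}e^{-c\Phi(j)}\le Ce^{-c'k}.$$
The weight $v$ of Proposition \ref{nash} is covariant, and
$$\EE\left[1/v(o);\,o\in M\right]\le e^{-s}+Cr^2e^{-c'k}\le e^{-s}+Ce^{-c'k/2}.$$
The claim follows from Proposition \ref{converse}.
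\end{proof}

\begin{rem}
Condition $(R_1)$ holds trivially with $\ell=\lceil m\rceil$. On the lamplighter group, this choice leads to the exponent $(t/\log^2t)^{1/3}$. Proposition \ref{thin} is what closes the gap with the lower bound.
\end{rem}

\subsection{From traps to the lower bound}

It is not enough that traps exist: one particular trap must be reached with sufficient probability. We look for it along a sequence of vertices that the walk is likely to hit.

\begin{proposition}\label{lower}
There exists $C$ such that, for large $t$,
$$\PP\left(o\in M,\ q_t(o,o)<e^{-C\Theta(t)}\right)\le e^{-t}.$$
\end{proposition}

\begin{proof}
Put $k=\Theta(t)$, and choose $m\ge1$ with $\Phi(m)\le2k$ and $t/m\le4k^2$. By the lower bound in \eqref{S2} and Theorem \ref{radius}, there is an integer $R\in[k,Ck]$ such that, for every vertex $z$,
\begin{equation}\label{blob}
\PP\big(|\cC_z|\ge m,\ \cC_z\subset B_\omega(z,R)\big)\ge e^{-Ck}.
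\end{equation}

\emph{Step 1: traps.} Let $y$ be at distance $2R$ from $z$ in $G$, and fix a geodesic $y=w_0,\dots,w_{2R}=z$ of $G$. Let $\mathcal T(z,y)$ be the event that there is a set $K\ni z$ with the following properties:
\begin{itemize}
\item $|K|\ge m$, and each point of $K$ is joined to $z$ by an open path in $K$ of length at most $R$;
\item if $w_j$ is the first point of the geodesic in $K$, then the path $w_0,\dots,w_j$ is open, and every other edge that leaves $K$ or touches $\{w_1,\dots,w_{j-1}\}$ is closed.
\end{itemize}
Note that $j\ge R$, and that $\mathcal T(z,y)$ depends only on the edges with both ends in $B(z,2R)$. A configuration of the event in \eqref{blob} can be turned into one of $\mathcal T(z,y)$, with $K=\cC_z$, by changing only edges that touch the geodesic. Multiplying \eqref{blob} by $\kappa^{D(2R+1)}$, we get
\begin{equation}\label{delta}
\PP(\mathcal T(z,y))\ge\delta:=e^{-C_1k}.
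\end{equation}

Suppose that $y\in M$ and that $\mathcal T(z,y)$ occurs. Let $f=1$ on $K$, $f(w_i)=i/j$ for $0\le i<j$, and $f=0$ elsewhere. Then $t\cE(f)/\|f\|_2^2\le t/(Rm)\le4k$. By Proposition \ref{easy}, there is a vertex $x$ such that
\begin{equation}\label{deep}
x\in B_\omega(y,4R),\qquad q_t(x,x)\ge e^{-4k}/V(2R)\ge e^{-Ck}.
\end{equation}

\emph{Step 2: likely vertices.} Put
$$Q=V(4R),\qquad J=\lceil(t+\log Q)/\delta\rceil,\qquad N=Q(J+1).$$
By \eqref{size}, $N\le e^{Ck}$. Set $y_1=o$. Given $A_i=\{y_1,\dots,y_i\}$ with $i<N$, reveal the edges touching $A_i$. They determine the law of the continuous-time walk from $o$ up to its exit from $A_i$. If this walk exits by time $t/2$ with probability less than $1/2$, stop. Otherwise let $y_{i+1}\notin A_i$ be the first vertex at which it exits by time $t/2$ with probability at least $1/(2DN)$.

If $o\in M$ and the construction stops at some $i<N$, then
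$$q_t(o,o)\ge\frac1D\sum_{x\in A_i}q_{t/2}(o,x)^2\ge\frac1{4DN},$$
and the desired bound holds.

\medskip

\emph{Step 3: finding a trap.} Colour the vertices of $G$ deterministically with $Q$ colours, so that vertices of the same colour are at distance greater than $4R$. Give $B(z,2R)$ the colour of $z$. Balls of one colour are disjoint.

Fix a colour and run the construction of Step 2. Whenever $y_{i+1}$ is the first term to enter a ball $B(z,2R)\not\ni o$ of this colour, reveal in addition all the edges with both ends in that ball. None of them was revealed before, and $y_{i+1}$ is at distance $2R$ from $z$. By \eqref{delta}, $\mathcal T(z,y_{i+1})$ has conditional probability at least $\delta$. So the probability that $J$ such balls are entered and no trap is found is at most $(1-\delta)^J\le e^{-t}/Q$.

If the construction reaches $y_N$, then $J+1$ of the $y_i$ share a colour. They are the centres of $J+1$ balls of that colour, at most one of which contains $o$. Consequently, outside an event of probability $e^{-t}$, either the construction stops early or $\mathcal T(z,y_i)$ occurs for some $z$ and $i$.

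In the latter case, suppose $o\in M$ and take $x$ as in \eqref{deep}, with $y=y_i$. For large $t$ we have $t\ge16R$, so the walk from $y_i$ hits $x$ by time $t/2$ with probability at least $D^{-4R}/2$. Hence the walk from $o$ hits $x$ by time $t$ with probability at least $e^{-Ck}$. The strong Markov property and the monotonicity of $s\mapsto q_s(x,x)$ give $q_t(o,x)\ge e^{-Ck}$. Finally,
$$q_t(o,o)\ge q_{2t}(o,o)\ge q_t(o,x)^2/D\ge e^{-Ck}.\qedhere$$
\end{proof}

We can now prove Theorem \ref{general}. Apply Markov's inequality to Proposition \ref{upper}, and use Proposition \ref{lower}, at the times $t=2^i$. By \eqref{size}, the exceptional probabilities are summable. The Borel--Cantelli lemma, monotonicity in $t$ and \eqref{doub} show that almost surely on $\{o\in M\}$, for all large $t$,
$$e^{-C\Theta(t)}\le q_t(o,o)\le e^{-c\min(\Theta(t),\Gamma(t))}.$$
By transitivity, the same holds at every vertex. The two propositions also give these bounds in the mean. One returns to discrete time by \eqref{disc}, where the term $e^{-cn}$ is negligible by \eqref{size}. This proves Theorem \ref{general}, and with it Theorem \ref{main} and Corollary \ref{cor}.

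\bigskip

We end with the case that our results leave open. If $G$ has intermediate growth and does not satisfy $(I_1)$, the two bounds of Theorem \ref{general} need not match. One would expect the return probability on the cluster to behave like the larger of $P^G_{2n}(o,o)$ and $e^{-\Theta(n)}$. Proposition \ref{converse} still applies, but Proposition \ref{iso} would have to be replaced by a comparison of the Dirichlet eigenvalues of large subsets of the cluster with those of $G$.

\end{document}
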